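\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\vol}{{\rm vol}\hskip0.02cm}
\newcommand{\tr}{{\rm tr}\hskip0.02cm}
\newcommand{\re}{{\rm Re}\hskip0.02cm}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newenvironment{remark}[1]{\medskip\par\noindent{\bf #1.}\rm}
{\medskip\par\noindent}

\newenvironment{proof}[1]{\medskip\par\noindent{\sc #1.\ }}
{~\rule{0.5em}{0.5em}\medskip\par}

\begin{document}

\title{\LARGE{\bf{Separable Banach spaces without Auerbach bases}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{large}

\noindent{\bf Abstract.} A biorthogonal system $\{(x_j,f_j)\}$ in a
Banach space is called an {\it Auerbach system} if
$\|x_j\|=\|f_j\|=1$ for all $j$. It is called an {\it Auerbach
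basis} if, in addition, the $x_j$ span a dense subspace and the
$f_j$ separate points. In finite dimensions such bases are supplied
by circumscribed parallelepipeds of minimal volume. Banach (1932)
asked whether they exist in all separable Banach spaces. We show
that the answer is negative. Our results are: {\bf (1)} Each
infinite dimensional Hilbert space has a uniformly convex and
uniformly smooth norm, arbitrarily close to the original one, in
which no Auerbach system is fundamental and no Auerbach system is
total. The fourth power of this norm is a polynomial. {\bf (2)} Each
separable Banach space containing $c_0$ has an equivalent norm in
which no Auerbach system is fundamental. \vskip1cm

\section{Introduction}

Minimization of volume is the source of several basic structures in
a finite dimensional normed space. Among them are Auerbach bases,
John's decomposition of the identity, and the minimal-volume
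sufficient enlargements described by Ostrovskii \cite{Ost08,Ost11}.
All three lead to the same condition, which does not mention volume
and makes sense in every Banach space. The purpose of this paper is
to show that in infinite dimensions the condition can be impossible
to satisfy, even for a small polynomial perturbation of a Hilbert
space. This solves Banach's problem on Auerbach bases.

\subsection{Notation and definitions}

The scalars may be real or complex, except in statements involving
volume, where they are real. The closed unit ball of a Banach space
$X$ is denoted by $B_X$. A pair $(x,f)\in X\times X^*$ is called
{\it norming} if $\|x\|=\|f\|=f(x)=1$.
\medskip

In a Hilbert space we write $|\cdot|$ for norms of vectors and of
operators. Inner products are linear in the first variable, and
$a\otimes b$ is the operator $h\mapsto\la h,b\ra a$. Thus
$(a\otimes b)^*=b\otimes a$ and $\tr((a\otimes b)B)=\la Ba,b\ra$.

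\begin{definition}\label{D:A} {\rm A family
$\{(x_j,f_j)\}_{j\in\Gamma}$ of norming pairs is called an {\it
Auerbach system} if $f_i(x_j)=0$ for $i\ne j$. The system is {\it
fundamental} if the linear span of $\{x_j\}$ is dense in $X$, and
{\it total} if $\bigcap_j\ker f_j=\{0\}$. An Auerbach system with
both properties is called an {\it Auerbach basis}.}
\end{definition}

Definition \ref{D:A} does not require convergence of any expansions.
In the next definition we require convergence, but drop
biorthogonality.

\begin{definition}\label{D:R} {\rm A {\it norming resolution of the
identity} in $X$ consists of norming pairs $(x_j,f_j)$ and numbers
$\lambda_j>0$ $(j\in\Gamma)$ such that
\begin{equation}\label{E:res}
x=\sum_{j\in\Gamma}\lambda_jf_j(x)x_j\qquad\forall x\in X.
\end{equation}
Here it is enough that the partial sums converge weakly along some
fixed family of finite subsets of $\Gamma$ which is directed by
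inclusion and covers $\Gamma$.}
\end{definition}

Let $X$ be finite dimensional. The centers of the facets of a
minimal-volume parallelepiped containing $B_X$ lie in $B_X$ and
give an Auerbach basis, see \cite{Day47,PS91}. The contact points of
$B_X$ with its maximal-volume ellipsoid give a norming resolution of
the identity \cite{Joh48}.
\medskip

The third example is the starting point of this paper. A symmetric
convex body $A\subset X$ is a {\it sufficient enlargement} (SE) for
$X$ if each Banach space $Y$ containing $X$ isometrically can be
projected onto $X$ so that the image of $B_Y$ lies in $A$. An SE of
the least possible volume is called an MVSE. By \cite[Theorem
3]{Ost08}, each MVSE is a linear image of a zonotope generated by
multiples of columns of a totally unimodular matrix. Spaces having
an MVSE other than a parallelepiped are characterized in
\cite{Ost11} in terms of Auerbach bases. In Section \ref{S:MVSE} we
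derive from \cite{Ost08} the following fact. It is not used in the
proofs of the main results.

\begin{proposition}\label{P:MVSE} Each MVSE for a finite dimensional
space is the Minkowski sum $\sum_j\lambda_j[-x_j,x_j]$ for some
finite norming resolution of the identity {\rm(\ref{E:res})}.
\end{proposition}

In the Remarks to Chapter VII of \cite{Ban32}, Banach recorded
Auerbach's finite dimensional theorem and asked whether it holds in
every separable Banach space. Day \cite{Day62} found an infinite
Auerbach system in each infinite dimensional space. Davis and
Johnson \cite{DJ73} constructed bounded fundamental biorthogonal
systems in separable spaces, and Ovsepian and Pe\l czy\'nski
\cite{OP75} constructed bounded systems which are both fundamental
and total. The strongest general result is due to Pe\l czy\'nski
and, independently, to Plichko (see \cite[Chapter 1]{HMVZ08}).

\begin{theorem}\label{T:Pel} {\rm\cite{Pel76}} For each $\ep>0$,
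each separable Banach space has a fundamental and total biorthogonal
system with $\|x_j\|=1$ and $\|f_j\|\le1+\ep$.
\end{theorem}

Nonseparable spaces without Auerbach bases are known, see
\cite{GLT93,HKR20}. To the best of my knowledge, the separable case,
that is, the case $\ep=0$ of Theorem \ref{T:Pel}, has remained open.
See \cite{GMZ16,HMVZ08} for accounts of the problem.

\subsection{Statements of the main results}

\begin{theorem}\label{T:H} Let $H$ be an infinite dimensional
Hilbert space and $0<\theta\le\frac14$. There exist a unit vector
$u\in H$ and a self-adjoint operator $M$ on $H$ with $|M|\le\theta$
such that
\begin{equation}\label{E:norm}
\|x\|=\left(|x|^4+|\la x,u\ra|^2\la Mx,x\ra\right)^{1/4}
\end{equation}
is a uniformly convex and uniformly smooth norm, and the space
$X=(H,\|\cdot\|)$ satisfies the conditions:
\medskip

\noindent{\rm (a)} $X$ has no norming resolution of the identity;
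\medskip

\noindent{\rm (b)} $X$ has neither a fundamental Auerbach system nor
a total Auerbach system.
\end{theorem}

For $H=\ell_2$ we get a separable Banach space without Auerbach
bases. The second result is proved by a different method. It applies,
for example, to $c_0$, to $C[0,1]$, and to the space of compact
operators on $\ell_2$.

\begin{theorem}\label{T:c0} Each separable Banach space containing
an isomorphic copy of $c_0$ has an equivalent norm in which there is
no fundamental Auerbach system.
\end{theorem}

\begin{remark}{Remarks. 1} The norm (\ref{E:norm}) satisfies
$(1-\theta)|x|^4\le\|x\|^4\le(1+\theta)|x|^4$. It coincides with
$|\cdot|$ on the hyperplane $u^\perp$, so $X$ has an Auerbach system
whose closed span has codimension one. The degree four cannot be
lowered, since a norm whose square is a quadratic form has
orthonormal bases.
\smallskip

\noindent{\bf 2.} The absence of Auerbach bases is not stable. If
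$\{(x_j,f_j)\}$ is as in Theorem \ref{T:Pel}, then it is an Auerbach
basis for the $(1+\ep)$-equivalent norm
$\max\{\|x\|,\sup_j|f_j(x)|\}$. For this reason both proofs rest on
exact identities.
\smallskip

\noindent{\bf 3.} The condition (a) passes to $X\oplus_2Z$ for every
Banach space $Z$. In fact, if $((x,z),(f,g))$ is a norming pair of
the sum, then $f(x)=\|f\|\|x\|$. So the compression to $X$ of a
norming resolution is, after deleting zero terms, a norming
resolution. Hence each space with a complemented copy of $\ell_2$,
for example $L_p(0,1)$ with $1<p<\infty$, has an equivalent norm in
which no Schauder basis is an Auerbach basis.
\smallskip

\noindent{\bf 4.} I do not know whether every infinite dimensional
separable Banach space has an equivalent norm without Auerbach
bases.
\end{remark}

\section{Proof of Theorem \ref{T:H}}

We reduce the theorem to three lemmas. The first two hold for an
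arbitrary unit vector $u$ and an arbitrary self-adjoint $M$ with
$|M|\le\theta\le\frac14$. The third one provides the choice of $u$
and $M$. For $x\in H$ with $|x|=1$ we let
\begin{equation}\label{E:w}
w(x)=x+\frac12\left(\la Mx,x\ra\la x,u\ra u+|\la x,u\ra|^2Mx\right).
\end{equation}
It is clear that
\begin{equation}\label{E:close}
|w(x)-x|\le\theta|\la x,u\ra|\quad\hbox{ and }\quad \la
x,w(x)\ra=\|x\|^4\in[1-\theta,1+\theta].
\end{equation}

\begin{lemma}\label{L:norm} The formula {\rm(\ref{E:norm})} defines
a uniformly convex and uniformly smooth norm. If $(z,f)$ is a
norming pair for this norm, then $f$ is a positive multiple of
$\la\,\cdot\,,w(z/|z|)\ra$.
\end{lemma}

\begin{lemma}\label{L:expand} Let $\{(z_j,f_j)\}_{j\in\Gamma}$ be an
Auerbach system for the norm {\rm(\ref{E:norm})}. If it is
fundamental or total, then $h=\sum_jf_j(h)z_j$ for each $h\in H$,
and the series converges unconditionally.
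\end{lemma}

\begin{lemma}[Main lemma]\label{L:main} On each infinite dimensional
Hilbert space $H$ there exist a bounded self-adjoint operator
$M\ne0$ and a unit vector $u$ with the following property. Let
$x_j\in H$ and $\mu_j\ge0$ satisfy $|x_j|=1$ and $\sum_j\mu_j=1$,
and let $D=\sum_j\mu_j\,x_j\otimes x_j$. If $b\in H$ is such that
$DM+b\otimes u$ is self-adjoint, then
\begin{equation}\label{E:main}
|b|^2>2\sum_j\mu_j\la Mx_j,x_j\ra^2.
\end{equation}
\end{lemma}

\begin{proof}{Proof of Theorem \ref{T:H}} (The lemmas are proved
below.) Let $u$ and $M$ be as in Lemma \ref{L:main}. The property
stated there is preserved when $M$ is multiplied by a positive
number, so we may assume that $|M|\le\theta$. By Lemma \ref{L:norm}
the norm has the required convexity and smoothness. By Lemma
\ref{L:expand}, (a) implies (b). It remains to prove (a).
\medskip

Assume that $X$ has a norming resolution of the identity. We
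normalize its vectors in the norm $|\cdot|$ and use Lemma
\ref{L:norm}. We get vectors $x_j$ with $|x_j|=1$ and new numbers
$\lambda_j>0$ such that
\begin{equation}\label{E:resH}
h=\sum_j\lambda_j\la h,w_j\ra x_j\qquad\forall h\in H,
\end{equation}
where $w_j=w(x_j)$ and the convergence is as in Definition
\ref{D:R}. Let $s_j=\la x_j,u\ra$ and $q_j=\la Mx_j,x_j\ra$.
\medskip

By (\ref{E:close}), the real part of $\la u,w_j\ra\la x_j,u\ra$ lies
between $(1-\theta)|s_j|^2$ and $(1+\theta)|s_j|^2$. We apply
(\ref{E:resH}) to $u$, take the inner product with $u$, and get
\begin{equation}\label{E:sigma}
\frac1{1+\theta}\le\sigma:=\sum_j\lambda_j|s_j|^2\le\frac1{1-\theta}.
\end{equation}
For an arbitrary $h$ with $|h|=1$ we have, again by (\ref{E:close}),
$$\re\left(\la h,w_j\ra\la x_j,h\ra\right)\ge
|\la x_j,h\ra|^2-\theta|s_j||\la x_j,h\ra|\ge
\left(1-\frac\theta2\right)|\la x_j,h\ra|^2-\frac\theta2|s_j|^2.$$
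Together with (\ref{E:resH}) and (\ref{E:sigma}) this gives
\begin{equation}\label{E:bessel}
\sum_j\lambda_j|\la x_j,h\ra|^2\le
\frac{1+\theta\sigma/2}{1-\theta/2}\le\frac1{1-\theta}.
\end{equation}

Let $\mu_j=\lambda_j|s_j|^2/\sigma$, so that $\sum_j\mu_j=1$. We
introduce
$$F=\sum_j\lambda_j\,x_j\otimes x_j,\qquad
D=\sum_j\mu_j\,x_j\otimes x_j,\qquad
b=\frac1\sigma\sum_j\lambda_jq_j\overline{s_j}\,x_j.$$ By
(\ref{E:sigma}), (\ref{E:bessel}), and the Cauchy--Schwarz
inequality, the first two series converge unconditionally in the
weak operator topology, and the third one converges unconditionally
in the weak topology. The operator $F$ is bounded and self-adjoint,
and
\begin{equation}\label{E:b}
|b|^2\le\frac1{\sigma^2(1-\theta)}\sum_j\lambda_j|s_j|^2q_j^2
\le\frac{1+\theta}{1-\theta}\sum_j\mu_jq_j^2\le2\sum_j\mu_jq_j^2.
\end{equation}
Substituting (\ref{E:w}) into (\ref{E:resH}) we get
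$$I=F+\frac\sigma2\left(b\otimes u+DM\right).$$
Hence $DM+b\otimes u$ is self-adjoint, and (\ref{E:b}) contradicts
Lemma \ref{L:main}.
\end{proof}

\begin{proof}{Proof of Lemma \ref{L:norm}} Let
$Q(x)=|x|^4+|\la x,u\ra|^2\la Mx,x\ra$. For $x,h\in H$ the function
$Q(x+th)$ is a polynomial in $t\in\mathbb{R}$. Denote its
coefficient of $t^2$ by $a(x,h)$. The first summand of $Q$
contributes $2|x|^2|h|^2+4(\re\la x,h\ra)^2$ to $a(x,h)$. The
contribution of the second summand has absolute value at most
$6\theta|x|^2|h|^2$. Therefore
$$0\le a(x,h)\le8|x|^2|h|^2.$$
Thus $Q$ is convex. Also $Q(\alpha x)=|\alpha|^4Q(x)$ for all
scalars $\alpha$, and $(1-\theta)|x|^4\le Q(x)\le(1+\theta)|x|^4$.
Hence $Q^{1/4}$, which is the gauge of $\{x:Q(x)\le1\}$, is an
equivalent norm. We have
$$\frac12\left(\|x+h\|^4+\|x-h\|^4\right)=\|x\|^4+a(x,h)+\|h\|^4.$$
If $\|x\pm h\|\le1$, this gives $\|x\|^4\le1-\|h\|^4$, so the norm
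is uniformly convex. If $\|x\|=1$ and $\|h\|\le1$, it gives
$\frac12(\|x+h\|+\|x-h\|)\le1+O(\|h\|^2)$ uniformly in $x$, so the
norm is uniformly smooth.

If $(z,f)$ is a norming pair, then $\re f$ is the derivative of the
norm at $x=z/|z|$. The last statement of the lemma follows because
the derivative of $Q$ at $x$ is $h\mapsto4\,\re\la h,w(x)\ra$.
\end{proof}

\begin{proof}{Proof of Lemma \ref{L:expand}} Let $x_j=z_j/|z_j|$,
$w_j=w(x_j)$, and $c_j=\la x_j,w_j\ra$. By Lemma \ref{L:norm} we
have $\la x_i,w_j\ra=0$ for $i\ne j$, and
$f_j(h)z_j=c_j^{-1}\la h,w_j\ra x_j$.

For a finite set $\Phi\subset\Gamma$ we define
$U,W:\ell_2(\Phi)\to H$ by $Ua=\sum a_jx_j$ and $Wa=\sum a_jw_j$.
Then $C=W^*U$ is the diagonal operator with entries
$c_j\in[1-\theta,1+\theta]$. By (\ref{E:close}),
$$|W-U|\le\Big(\sum_{j\in\Phi}|w_j-x_j|^2\Big)^{1/2}
\le\theta|U^*u|\le\theta|U|.$$ Since $U^*U=C-(W-U)^*U$, we get
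$|U|^2\le1+\theta+\theta|U|^2$. So $|U|$ and $|W|$ have bounds which
do not depend on $\Phi$, and the same formulas define bounded
operators $U$, $W$, and $C$ on $\ell_2(\Gamma)$. Therefore
$$\Pi h:=UC^{-1}W^*h=\sum_jf_j(h)z_j$$
is a bounded operator, and the series converges unconditionally. We
have $\Pi z_j=z_j$ and $f_j(h-\Pi h)=0$ for all $j$ and $h$. The
first equality gives $\Pi=I$ for a fundamental system, and the
second gives $\Pi=I$ for a total system.
\end{proof}

\section{Proof of the Main Lemma}

The operator $M$ is an instance of the Friedrichs model
\cite{Fri48}, in which one vector is coupled to a multiplication
operator. Lemma \ref{L:trace} below is an identity of virial type.
The idea of getting such identities from commutators with a
translation group comes from spectral theory, see
\cite{Mou81,Put67}. No results of these works are needed.

\subsection{Construction of the operator}

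Let $J=(-100,100)$. For $t\in J$ we let
$$p(t)=1+t^2,\qquad g(t)=\frac1{10}\left(1-\frac{|t|}{100}\right),
\qquad e(t)=g(t)\,p(t)^{-5/8}.$$ The extensions of $e$ and $pe$ by
zero are Lipschitz functions on $\mathbb{R}$. Since
$pe'=g'p^{3/8}-\frac54te$, we have
\begin{equation}\label{E:ode}
(pe)'+pe'=2pe'+2te=2g'p^{3/8}-\frac12te.
\end{equation}
We need the following estimates of norms in $L_2(J)$:
\begin{equation}\label{E:numbers}
|e|\le\frac15\qquad\hbox{ and }\qquad |e|^2>16|g'|^2.
\end{equation}
The first one follows from $|e|^2\le10^{-2}\int_{\mathbb{R}}
(1+t^2)^{-1}dt=\pi/100$. For the second one observe that
$16|g'|^2=16\cdot200\cdot10^{-6}=0.0032$, whereas integration over
$[-1,1]$ gives $|e|^2\ge2\cdot(0.099)^2\cdot2^{-5/4}>0.004$.
\medskip

We write $H$ as the orthogonal sum of the line spanned by a unit
vector $u$ and a subspace $H_1$. If $H$ is separable, we identify
$H_1$ with $L_2(J)$. Otherwise we identify $H_1$ with an orthogonal
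sum of copies of $L_2(J)$. In this case $e$ and the other fixed
functions, when regarded as vectors, are placed in one chosen copy,
and multiplications and translations act on each copy separately.
The argument is the same in both cases.
\medskip

Let $T:H_1\to H_1$ be given by $(Ty)(t)=ty(t)$. For a scalar $s$ and
$y\in H_1$ we let
\begin{equation}\label{E:M}
M(su+y)=\la y,e\ra u+se+Ty.
\end{equation}
This operator is bounded and self-adjoint.

\subsection{Lemma on the trace}

The next lemma is the step which has no finite dimensional analogue.

\begin{lemma}\label{L:trace} Let $E=\sum_j\mu_j\,y_j\otimes y_j$,
where $y_j\in H_1$, $\mu_j\ge0$, and $\sum_j\mu_j|y_j|^2<\infty$.
Suppose that
\begin{equation}\label{E:comm}
TE-ET=\eta\otimes e-e\otimes\eta
\end{equation}
for some $\eta\in H_1$. Then
$$\sum_j\mu_j\la py_j,y_j\ra=-\re\la\eta,(pe)'+pe'\ra.$$
\end{lemma}

\begin{proof}{Proof} For $r\in\mathbb{R}$ let $(V_ry)(t)=y(t+r)$,
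$t\in J$, where $y$ is extended by zero outside $J$. The operators
$V_r$ are contractions, $V_r^*=V_{-r}$, and $V_r\to I$ strongly as
$r\to0$. Let $B_ry=p\cdot V_ry$. Then $B_r$ is bounded and
$$B_rT-TB_r=rB_r.$$
We multiply (\ref{E:comm}) by $B_r$ and take traces. Since $E$ is of
trace class and $T$ is bounded, we get
$$r\,\tr(EB_r)=\tr((TE-ET)B_r)=\la B_r\eta,e\ra-\la B_re,\eta\ra.$$
For $r\ne0$ the real part of this equality can be written as
$$\sum_j\mu_j\,\re\la B_ry_j,y_j\ra=
\re\left\la\eta,\ \frac{V_{-r}(pe)-pe}r-p\,\frac{V_re-e}r\right\ra.$$
Let $r\to0$. By dominated convergence the left-hand side tends to
$\sum_j\mu_j\la py_j,y_j\ra$. The difference quotients on the
right-hand side are uniformly bounded, because the extensions of $e$
and $pe$ by zero are Lipschitz. They converge almost everywhere, and
hence in $L_2(J)$, to $-(pe)'$ and $e'$, respectively.
\end{proof}

\subsection{Completion of the proof}

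\begin{proof}{Proof of Lemma \ref{L:main}} Let $u$ and $M$ be as in
(\ref{E:M}), and let $x_j$, $\mu_j$, $D$, and $b$ be as in the
statement. The self-adjointness of $DM+b\otimes u$ means that
\begin{equation}\label{E:MD}
MD-DM=b\otimes u-u\otimes b.
\end{equation}
Let $q_j=\la Mx_j,x_j\ra$. Assume, contrary to (\ref{E:main}), that
\begin{equation}\label{E:contrary}
|b|^2\le2\sum_j\mu_jq_j^2.
\end{equation}

We write $x_j=s_ju+y_j$ with $y_j\in H_1$, so that
$|s_j|^2+|y_j|^2=1$. Let
$$E=\sum_j\mu_j\,y_j\otimes y_j,\qquad
\eta=\sum_j\mu_j\overline{s_j}\,y_j,$$
$$\delta=\sum_j\mu_j|y_j|^2,\qquad \tau=\sum_j\mu_j|Ty_j|^2.$$
Then $|E|\le\delta\le1$ and $\delta+\tau=\sum_j\mu_j\la
py_j,y_j\ra$. The operator $D$ acts by
$$Du=(1-\delta)u+\eta,\qquad Dy=\la y,\eta\ra u+Ey\quad(y\in H_1).$$
Denote by $P$ the orthogonal projection onto $H_1$. We use
(\ref{E:MD}) twice: first to compute $\delta+\tau$, and then to
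estimate it from below.
\medskip

We apply (\ref{E:MD}) to $y\in H_1$ and then apply $P$. The result
is
$$TEy+\la y,\eta\ra e-ETy-\la y,e\ra\eta=0,$$
which is (\ref{E:comm}). By Lemma \ref{L:trace} and (\ref{E:ode}),
\begin{equation}\label{E:exact}
4(\delta+\tau)=2\,\re\la T\eta,e\ra-8\,\re\la\eta,g'p^{3/8}\ra.
\end{equation}

Now we apply (\ref{E:MD}) to $u$ and then apply $P$. Since $Mu=e$,
we get $(1-\delta)e+T\eta-Ee=Pb$. Hence
\begin{equation}\label{E:column}
|T\eta+e|\le|b|+2\delta|e|\le|b|+2|e|\sqrt\delta.
\end{equation}
By (\ref{E:M}) we have $q_j=\la
Ty_j,y_j\ra+2\,\re(\overline{s_j}\la y_j,e\ra)$, and so
$|q_j|\le|Ty_j|+2|e||y_j|$. Therefore (\ref{E:contrary}) and the
Minkowski inequality imply
$$|b|\le\sqrt2\left(\sqrt\tau+2|e|\sqrt\delta\right).$$
By (\ref{E:numbers}) we have $(2\sqrt2+2)|e|\le1$. Thus
(\ref{E:column}) gives
\begin{equation}\label{E:three}
|T\eta+e|^2\le\left(\sqrt{2\tau}+\sqrt\delta\right)^2\le3(\delta+\tau).
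\end{equation}
Also, the definition of $\eta$ and the Cauchy--Schwarz inequality
give
\begin{equation}\label{E:one}
|p^{1/2}\eta|^2\le\sum_j\mu_j|p^{1/2}y_j|^2=\delta+\tau.
\end{equation}

We add (\ref{E:three}) and (\ref{E:one}) and use (\ref{E:exact}).
The terms $2\,\re\la T\eta,e\ra$ cancel; the exponent $5/8$ was
chosen for this purpose. Since $p\ge1$, we obtain
\begin{align*}
|T\eta|^2+|e|^2+|p^{1/2}\eta|^2&\le-8\,\re\la
p^{1/2}\eta,g'p^{-1/8}\ra\\
&\le8|p^{1/2}\eta||g'|\le|p^{1/2}\eta|^2+16|g'|^2.
\end{align*}
Hence $|e|^2\le16|g'|^2$. This contradicts (\ref{E:numbers}).
\end{proof}

\section{Proof of Theorem \ref{T:c0}}

The norm used here is modeled on the norm of Read \cite{Rea18}, in
the form given to it by Kadets, L\'opez, Mart\'\i n, and Werner
\cite{KLMW20}. From these papers we take the idea of adding to the
norm of $c_0$ an $L_1$-type seminorm whose supporting functionals
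cannot cancel finitely supported ones. Added terms which keep
norming functionals away from zero appear in the nonseparable
examples of \cite{GLT93}.

\begin{proof}{Proof} By Sobczyk's theorem \cite{Sob41}, a copy of
$c_0$ in a separable Banach space is complemented. So we may assume
that the space is $X=c_0\oplus Z$. Let $\{e_k\}_{k=0}^\infty$ be the
unit vector basis of $c_0$. For $y=\sum_ky(k)e_k\in c_0$ and $0\le
t\le\frac12$ we let $\widehat y(t)=\sum_ky(k)t^k$. We introduce the
equivalent norm
$$\|(y,z)\|=\|y\|_\infty+\int_0^{1/2}|\widehat y(t)|\,dt+
2\left|\widehat y\left(1/2\right)\right|+\|z\|$$ and the non-zero
functional $v(y,z)=\widehat y(1/2)$.
\medskip

Assume that $\{(x_j,f_j)\}_{j\in\Gamma}$ is a fundamental Auerbach
system for this norm. Write $x_j=(y_j,z_j)$, and let $a_j=v(x_j)$
and $\Lambda=\{j:~a_j\ne0\}$. The set $\Lambda$ is non-empty because
the system is fundamental.
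\medskip

The four terms of the norm define an isometric embedding of $X$ into
the $\ell_1$-sum of $c_0$, $L_1(0,\frac12)$, the scalar field, and
$Z$. By the Hahn--Banach theorem the restriction of $f_j$ to $c_0$
has the form
\begin{equation}\label{E:fj}
f_j(y)=\gamma_j(y)+\int_0^{1/2}\widehat y(t)\beta_j(t)\,dt+
2\alpha_j\widehat y(1/2),
\end{equation}
where $\|\gamma_j\|_{\ell_1}\le1$, $\|\beta_j\|_{L_\infty}\le1$, and
$|\alpha_j|\le1$. The equality $f_j(x_j)=\|x_j\|$ implies that
$$\gamma_j(y_j)=\|y_j\|_\infty,\qquad
\beta_j\widehat y_j=|\widehat y_j|\ \hbox{ a.e.},\qquad
\alpha_ja_j=|a_j|.$$ For $j\in\Lambda$ we make three observations.
\begin{itemize}
\item[(i)] The functional $\gamma_j$ is finitely supported. In fact,
it is supported on the set where the non-zero sequence $y_j\in c_0$
has maximal absolute value.
\item[(ii)] After a change of $\beta_j$ on a null set,
$a_j\beta_j(t)\to|a_j|$ as $t\uparrow\frac12$. This holds because
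$\widehat y_j$ is continuous and $\widehat y_j(1/2)=a_j\ne0$.
\item[(iii)] $|f_j(e_0)|\ge2-1-\frac12=\frac12$, because
$|\alpha_j|=1$ and $\widehat e_0\equiv1$.
\end{itemize}

The functionals $f_j$ are uniformly bounded, and only finitely many
of them are non-zero at a given element of the dense linear span of
$\{x_j\}$. Hence $\{f_j(e_0)\}_{j\in\Gamma}\in c_0(\Gamma)$, and
(iii) shows that $\Lambda$ is finite. Therefore
\begin{equation}\label{E:v}
v=\sum_{j\in\Lambda}a_jf_j,
\end{equation}
since both sides are continuous and agree at each $x_i$.
\medskip

Let $A=\sum_{j\in\Lambda}|a_j|>0$ and
$\rho=\sum_{j\in\Lambda}a_j\beta_j$. We evaluate (\ref{E:v}) at
$e_k$. By (\ref{E:fj}) and (i), for all sufficiently large $k$ we
have $2^{-k}=\int_0^{1/2}t^k\rho(t)\,dt+2^{1-k}A$, that is,
$$2(k+1)(1-2A)=\int_0^{1/2}(k+1)2^{k+1}t^k\rho(t)\,dt.$$
The functions $(k+1)2^{k+1}t^k$ are probability densities on
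$[0,\frac12]$ which concentrate at $\frac12$ as $k\to\infty$. By
(ii), the right-hand side tends to $A>0$. The left-hand side is
either identically zero or unbounded. We get a contradiction.
\end{proof}

\section{Proof of Proposition \ref{P:MVSE}}\label{S:MVSE}

\begin{proof}{Proof} Let $A$ be an MVSE for a $d$-dimensional space
$X$. By \cite[Theorem 3]{Ost08}, $A$ is a polytope. By \cite[Lemma
1]{Ost04}, a polytopal MVSE for $X$ is also an MVSE for some norm
whose unit ball is a polytope containing $B_X$. We write this norm
as $\max_{j\le m}|f_j(x)|$, where $f_j\in B_{X^*}$. The $f_j$ define
an isometric embedding of the renormed space into $\ell_\infty^m$.
Consider a projection onto it which maps the unit ball of
$\ell_\infty^m$ into $A$, and let $z_1,\dots,z_m$ be the images of
the unit vectors. Then
$$x=\sum_{j=1}^mf_j(x)z_j\quad\forall x\in X,\qquad
Z:=\sum_{j=1}^m[-z_j,z_j]\subset A.$$ Taking Hahn--Banach extensions
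of the $f_j$, we see that $Z$ is an SE for $X$. Hence $Z=A$.
\medskip

We fix coordinates in $X$ and let $\Delta$ be the maximum of
$|\det[g_1,\dots,g_d]|$ over $g_1,\dots,g_d\in B_{X^*}$. For a
maximizing choice, the parallelepiped $\{x:~\max_i|g_i(x)|\le1\}$
has volume $2^d/\Delta$. It is an SE, again by the Hahn--Banach
theorem. The formula for the volume of a zonotope now gives
$$\sum_{j_1<\dots<j_d}|\det[z_{j_1},\dots,z_{j_d}]|=
2^{-d}\,\vol A\le\frac1\Delta.$$ By the Cauchy--Binet formula, the
operator $x\mapsto\sum_jg_j(x)z_j$ has determinant at most $1$ for
all $g_1,\dots,g_m\in B_{X^*}$. We fix $j$, let $g_i=f_i$ for $i\ne
j$, and let $g_j\in B_{X^*}$ be arbitrary. The determinant is then
$1+g_j(z_j)-f_j(z_j)$. Hence $f_j(z_j)=\|z_j\|$. It remains to
discard the indices with $z_j=0$ and to let $\lambda_j=\|z_j\|$ and
$x_j=z_j/\lambda_j$.
\end{proof}

\end{large}

\end{document}
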